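# Optimal Correlated Equilibrium in Extensive-Form Games Is EXP-Complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** A mediator who recommends whole strategies in an extensive-form game faces exponentially many incentive constraints. Deciding whether such a mediator can reach a given welfare was known to lie in EXP, to be PSPACE-hard in multiplayer games, and to be NP-hard with two players. We prove that the problem is EXP-complete, even for two-player games without chance moves and for two-player Bayesian games. In particular, it has no polynomial-time algorithm, with no complexity assumption needed. If incentives and welfare may be off by an inverse polynomial, the problem becomes PSPACE-complete for the same classes. As in hindsight rational learning, each memory state of a deviating player weights that player's local regrets, and we design games in which these weighted regrets express the constraints of a long computation.

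## 1 Introduction

How hard is it to find the best correlated equilibrium of a sequential game? In an explicit normal-form game, correlated equilibria (Aumann, 1974) can be optimized by linear programming (Gilboa & Zemel, 1989). An extensive-form game (EFG) has exponentially many strategies, so the same program optimizes over its *normal-form correlated equilibria* (NFCEs) only in exponential time. It has been open whether that cost is necessary.

Von Stengel & Forges (2008) show that maximizing welfare over NFCEs is NP-hard for two players without chance moves. For the same games, they optimize over *extensive-form correlated equilibria* (EFCEs) in polynomial time. NP-hardness for two-player Bayesian games follows from Chu & Halpern (2001). The closest work to ours is that of Cheval et al. (2025). They prove PSPACE-hardness for NFCEs in multiplayer games, and NP-completeness for EFCEs and several other relaxations. Their results leave a gap between PSPACE and EXP for NFCEs. To our knowledge, the gap for two players has run from NP to EXP.

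We close both gaps, as Table 1 summarizes. Our proofs have a parallel in the analysis of extensive-form regret minimization by Morrill et al. (2021). They treat each memory state of a deviating player as a time selection function (Blum & Mansour, 2007), and they split regret into memory-weighted regrets at single information sets. They then obtain efficient learners by keeping the number of memory states small. The same kind of decomposition appears in our hardness proofs. In an NFCE, the memory state is the entire recommendation, so a single action in the tree imposes exponentially many weighted constraints. We arrange for these constraints to say that one player's recommendation is a calibrated forecast of the other's. We then show that calibrated forecasts can encode alternating computations and interactive proofs.

**Table 1.** Deciding whether some NFCE reaches a welfare threshold.

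| games | earlier lower bound | exact (Theorem 4) | inverse-polynomial slack (Theorem 5) |
|---|---|---|---|
| two players, no chance | NP-hard | EXP-complete | PSPACE-complete |
| two-player Bayesian | NP-hard | EXP-complete | PSPACE-complete |
| general EFGs | PSPACE-hard | EXP-complete | PSPACE-complete |

Finding *some* NFCE is a different problem, which we do not address. It takes polynomial time at constant accuracy (Dagan et al., 2024; Peng & Rubinstein, 2024). Cheval et al. (2026) place it in PPAD and prove hardness under a support restriction. Anagnostides et al. (2026) prove related hardness results for polytope games.

## 2 Background

### 2.1 Games and Equilibria

An EFG is given as an explicit finite tree with information sets, rational chance probabilities, and rational payoffs. All games in this paper have perfect recall. In a *Bayesian game*, chance draws a private type for each player from an explicit joint distribution, and the players then act once, simultaneously.

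A pure strategy $s_i\in S_i$ picks an action $s_i(I)$ at each information set $I$ of player $i$. It *allows* $I$ if it takes the actions of player $i$ that lead to $I$. We write $u_i(s)$ for the payoff of profile $s$, averaged over chance. The *welfare* of a distribution $\mu$ over profiles is $\mathbb E_{s\sim\mu}\sum_i u_i(s)$.

The distribution $\mu$ is an *$\varepsilon$-NFCE* if
$$\mathbb E_{s\sim\mu}\big[u_i(\phi(s_i),s_{-i})-u_i(s)\big]\le\varepsilon$$
for every player $i$ and every swap deviation $\phi:S_i\to S_i$. An NFCE is a $0$-NFCE.

### 2.2 Threshold Problems

The *exact problem* takes a game and a rational $\tau$, and asks whether some NFCE has welfare at least $\tau$.

The *approximate problem* takes a game with payoffs in $[-1,1]$, a rational $\tau$, and a positive integer $1/\varepsilon$ in unary. It asks us to distinguish two cases: some NFCE has welfare at least $\tau$, or no $\varepsilon$-NFCE has welfare at least $\tau-\varepsilon$.

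All our reductions are deterministic, many-one, and polynomial time.

### 2.3 Memory States as Selection Functions

Fix $\mu$ and a player $i$. A swap deviation sees the whole recommendation, so its memory states are the strategies $y\in S_i$. Each selects part of $\mu$ through
$$\mathbb E_y[X]=\mathbb E_{s\sim\mu}\big[\mathbf 1\{s_i=y\}\,X\big].$$
The regret of memory state $y$ is
$$R_i(y)=\max_{y'\in S_i}\mathbb E_y\big[u_i(y',s_{-i})-u_i(s)\big]\ge0 .$$

The *counterfactual value* $v_I(a;s)$ (Zinkevich et al., 2007) is a sum over histories $h\in I$. Each term is the probability that chance and $s_{-i}$ lead to $h$, times player $i$'s expected payoff if $a$ is taken at $h$ and $s$ is followed afterward. The *memory-weighted immediate regret* is
$$\rho_{I,y}(a)=\mathbb E_y\big[v_I(a;s)-v_I(y(I);s)\big].$$

The next lemma is the decomposition of Morrill et al. (2021), with the whole recommendation as memory. Appendix A gives its short proof.

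**Lemma 1.** *The distribution $\mu$ is an $\varepsilon$-NFCE if and only if $\sum_yR_i(y)\le\varepsilon$ for every $i$. For all $y,y'\in S_i$,*
$$\mathbb E_y\big[u_i(y',s_{-i})-u_i(s)\big]=\sum_{I\text{ allowed by }y'}\rho_{I,y}(y'(I)).$$
*Consequently, $\rho_{I,y}(a)\le R_i(y)$ whenever $y$ allows $I$. If $\rho_{I,y}(a)\le0$ for all $I$ and $a$, then $R_i(y)=0$.*

## 3 Forecast Systems

What can exponentially many weighted constraints express? Correlated equilibrium is closely tied to calibration (Foster & Vohra, 1997), so we answer with a problem about forecasts. A prior over bit strings must admit several calibrated forecasters, each restricted to its own set of forecasts.

**Definition 1.** A *forecast system* consists of a dimension $n$, an explicit list of $K$ *modes*, and a Boolean circuit $\Psi(\beta,k)$. The circuit takes a *forecast* $\beta\in\{0,\frac12,1\}^n$ and a mode $k$. A *$\gamma$-model* is a random triple $(x,\beta,k)$, with $x\in\{0,1\}^n$, that satisfies three conditions.

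- **(M1)** $\Pr[\Psi(\beta,k)=0]\le\gamma$.
- **(M2)** $\mathbb E[f(\beta,k)(x_i-\beta_i)]\le\gamma$ for every coordinate $i$ and every function $f$ into $[-1,1]$.
- **(M3)** $\mathbb E[f(x)(1-K\,\mathbf 1\{k=\kappa\})]\le\gamma$ for every mode $\kappa$ and every function $f$ into $[-1,1]$.

A *model* is a $0$-model. Equivalently, $\Psi$ always accepts, $\mathbb E[x\mid\beta,k]=\beta$, and $k$ is uniform and independent of $x$.

The functions $f$ are signed selection functions. One player's memory states will supply those in (M2), and the other player's will supply those in (M3).

**Theorem 1.** *(a) Deciding whether a forecast system has a model is EXP-hard.*

*(b) It is PSPACE-hard to distinguish systems that have a model from systems that have no $\gamma$-model, where $\gamma=1/(3K^2(n+3))$.*

The proofs, in Appendix B, rest on the following ideas.

**Alternation.** Let $x$ encode a configuration of an alternating machine. In some modes, the only permitted forecasts are midpoints between a configuration and a successor. Calibration then forces the successor into the support of the prior. A similar simulation underlies the EXP-hardness of two-agent logics of common knowledge (Halpern & Moses, 1992, after Fischer & Ladner, 1979).

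**Interaction.** Let $x$ encode the transcript of a public-coin proof. Mode $k$ reveals the first $k$ rounds and forecasts $\frac12$ for the next coin, which forces that coin to be fair given the past. Showing a random prefix to a second party is a device of Ito et al. (2009).

A small game tree cannot evaluate $\Psi$ directly, so we make its checks local.

**Definition 2.** A *cell* assigns values in $\{0,\frac12,1\}$ to at most three coordinates. Two cells *conflict* if they give some coordinate different values. A *test* is a nonempty list of distinct cells on the same coordinates, called its *scope*.

A *local system* is a list of tests that includes, for each coordinate, a *basic test* listing all three of its values. A forecast is *admissible* if it agrees with a cell of every test. In addition, $K$ cells of the form $\beta_i=\frac12$ in basic tests are *marked*. Every admissible $\beta$ must agree with exactly one marked cell, whose index is $k(\beta)$.

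We view a local system as the forecast system that accepts $(\beta,k)$ when $\beta$ is admissible and $k=k(\beta)$.

**Lemma 2.** *A forecast system can be converted in polynomial time into a local system with the same modes. If the original has a model, so does the local system. If the local system has a $\gamma$-model, so does the original.*

The difficulty is that the wire values of $\Psi$ must not leak into $x$, since that could violate (M3). We represent a wire by a fresh fair bit, and store its value in whether the forecaster knows that bit.

## 4 Games That Enforce Calibration

We now turn a local system into a game between Alice (player 1) and Bob (player 2). Alice's recommendation will contain $x$, and Bob's will encode $\beta$.

### 4.1 With Chance

Chance draws one of the following type pairs uniformly. Let $J$ be the number of pairs.

- For every test $T$ and coordinate $i$ in its scope, there is a pair in which Alice has type $i$ and Bob has type $T$.
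- For every mode $\kappa$, there is a pair in which Alice has type $\kappa$ and Bob's type is the basic test containing marked cell $\kappa$.

Bob of type $T$ gives a report from $\{0,\frac12,1,\text{low},\text{high}\}$ for each coordinate in the scope. His action is *regular* if the reports form a cell of $T$. Alice of type $i$ names a bit $x_i$. Alice of type $\kappa$ passes or bets.

At a pair $(i,T)$, Bob is paid for his report on $i$. He gets $-(x_i-q)^2$ for a number $q$, gets $-x_i/2$ for low, and gets $-(1-x_i)/2$ for high. Alice gets $q(1-q)$ if his action is regular and $-1$ otherwise.

At a pair with a mode, passing gives both players $0$. Betting gives Alice $1/K-\mathbf 1\{\text{Bob reports }\frac12\}$ and gives Bob $-2$.

**Theorem 2.** *If the local system has a model, this Bayesian game has an NFCE of welfare $0$. If the game has an $\varepsilon$-NFCE of welfare at least $-\varepsilon$, the system has a $20K^2J^2\varepsilon$-model.*

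The proof is in Appendix C.

### 4.2 Without Chance

Can two players do the same without chance? A pure profile now reaches a single leaf, and the mediator knows which one. Random spot checks therefore no longer tie two long recommendations together.

Our solution is to store Bob's forecast in his continuation values. He passes through one stage per cell, and at each stage he may stop and wager that the cell is wrong. A continuation value of $1$ deters every wager. A value of $0$ deters them only if the cell matches his posterior. The welfare threshold forces one value of $0$ in every test.

List the cells of all tests as $C_1,\dots,C_m$. While doing so, insert copies of the empty cell, each forming its own test, so that $C_1$ is empty and each marked cell is followed by an empty cell. Put
$$L=m+1,\qquad m_0=m-(\text{number of tests}),\qquad B=10L^3,\qquad M=4BL .$$

**Moves.** The game $\Gamma$ proceeds as follows.

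1. Alice secretly makes one of three kinds of move:
   - *wait*;
   - *audit$(p,d,r)$*, where $1\le p\le m$, $d\in\{-1,0,1\}$, and $r\in\{0,1\}$;
   - *bet$(p)$*, where $C_p$ is marked.

   Her *position* $e$ is $L$ if she waits and $p$ otherwise.
2. At stage $p=1,\dots,m$, Bob knows only that $e\ge p$. He continues, or he stops the game in one of three ways, where $\sigma=\pm1$:
   - *quit*;
   - *challenge$(i,q,\sigma)$*, where $C_p$ assigns $q$ to coordinate $i$;
   - *guess$(e',\sigma)$*, where $1\le e'\le L$, available at stage $1$ only.

   If he challenges and Alice waited, she learns only $i$ and names a bit $x_i$.
3. If Bob continues at stage $p$ and $e=p$, he learns that $e=p$. He then gives an *answer* $(d',r')\in\{-1,0,1\}\times\{0,1\}$, and the game ends. The game also ends if he continues at stage $m$ and $e=L$.

**Payoffs.** Table 2 gives Alice's payoff and Bob's *base payoff* $b\in[-1,1]$. Bob also receives a transfer that depends only on Alice's first move. It is $0$ after wait, $-M$ after a bet, and $-1-(1+Lp+BL)d$ after audit$(p,d,r)$. The transfer affects welfare but cancels from all of Bob's regrets.

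**Table 2.** Payoffs in $\Gamma$. Leaves in the first two rows are *regular*, and all others are *irregular*.

| leaf | $b$ | Alice, after wait or audit | Alice, after a bet |
|---|---|---|---|
| Alice waits, Bob never stops | $0$ | $0$ | |
| audit, $(d',r')=(d,r)$ | $d$ | $1$ | |
| audit, any other answer | $-1$ | $-M$ | |
| bet, answered | $0$ | | $1/K-\mathbf 1\{d'=0\}$ |
| quit | $0$ | $-M$ | $0$ |
| challenge | $\sigma(x_i-q)$ if $e=L$, else $0$ | $-M$ | $0$ |
| guess | $\sigma(\mathbf 1\{e=e'\}-1/L)$ | $-M$ | $0$ |

The tree has $O(L^2)$ nodes. Both players have perfect recall. Alice moves a second time only after waiting, and Bob always knows how many times he has continued.

**Theorem 3.** *If the local system has a model, $\Gamma$ has an NFCE of welfare $-m_0$. No NFCE of $\Gamma$ has welfare above $-m_0$. If $\gamma=100L^7\varepsilon\le1$ and $\Gamma$ has an $\varepsilon$-NFCE of welfare at least $-m_0-\varepsilon$, then the system has a $\gamma$-model.*

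The proof is in Appendix D.

## 5 The Complexity of Optimal Equilibria

Combining the constructions gives our main results. Appendix E supplies the remaining steps, including the upper bounds.

**Theorem 4.** *The exact problem is EXP-complete. It remains EXP-hard for two-player games without chance moves, and for two-player Bayesian games with boundedly many actions per type. In both cases, the payoffs can be integers of polynomial magnitude.*

**Theorem 5.** *The approximate problem is PSPACE-complete. It remains PSPACE-hard for two-player games without chance moves, and for two-player Bayesian games with boundedly many actions per type.*

The drop from EXP to PSPACE depends on relaxing the incentives. Relaxing only the welfare does not help in general.

**Corollary 1.** *For three-player games without chance moves and with payoffs in $[-1,1]$, it is EXP-hard to distinguish optimal NFCE welfare $\frac12$ from optimal NFCE welfare $0$.*

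### 5.1 Discussion

By the time hierarchy theorem, Theorem 4 gives a constant $c>0$ such that no deterministic algorithm solves the exact problem in time $2^{N^c}$ on inputs of length $N$. This holds on the very class of games where von Stengel & Forges (2008) optimize over EFCEs in polynomial time. The computational separation between the two concepts is therefore unconditional.

Every deviation used to extract a model changes one action at one information set. The hardness thus comes from what a deviation may condition on. This complements the results of Morrill et al. (2021), where the number of memory states governs the cost of learning.

## 6 Conclusions

We determined the complexity of optimizing over normal-form correlated equilibria in extensive-form games. The exact problem is EXP-complete, and inverse-polynomial slack makes it PSPACE-complete. Two players suffice for both results, and chance is unnecessary.

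Two ranges of accuracy remain open. Our PSPACE reduction needs slack that shrinks with the game, so it does not classify constant slack. Our EXP reduction uses exact incentives, so it does not establish EXP-hardness when the slack is exponentially small.

## A The Regret Decomposition

**Proof of Lemma 1.** A swap deviation chooses the image of each $y$ separately, which gives the first claim.

For the identity, fix a profile $s$ with $s_i=y$, and fix the outcome of every chance node. Let $U(h)$ be player $i$'s payoff when $s$ is followed from $h$. Along the play of $(y',s_{-i})$, the value $U$ starts at the payoff of $s$ and ends at the payoff of $(y',s_{-i})$. It changes only at histories $h\in I$ where player $i$ moves, and there it changes by $U(h\,y'(I))-U(h\,y(I))$. By perfect recall, such a history lies on the play exactly when chance and the other players lead to it and $y'$ allows $I$. Summing the changes, averaging over chance, and applying $\mathbb E_y$ gives the identity.

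Taking $y'$ to differ from $y$ only at $I$ gives the first consequence. The second follows because every term of the sum is nonpositive. ∎

## B Forecast Systems

### B.1 Alternation

**Proof of Theorem 1(a).** Every language in EXP is decided by a one-tape alternating machine in polynomial space (Chandra et al., 1981). We may assume that each nonhalting configuration has two successors, possibly equal. We may also assume that the machine clears its tape and parks its head before accepting, so there is a unique accepting halting configuration $c_{\rm acc}$. Fix an input with initial configuration $c_0$. Let $H=2^{\mathrm{poly}}$ bound the number of configurations.

**Closed sets.** A *node* is a pair $(c,t)$ of a configuration and a time $0\le t\le H$. For $j\in\{1,2\}$, define the set of nodes $E_j(c,t)$ as follows.

- If $t<H$ and $c$ is universal, it contains the $j$th successor of $c$ at time $t+1$.
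- If $t<H$ and $c$ is existential, it contains both successors at time $t+1$.
- If $t<H$ and $c$ is halting, it contains $(c,t+1)$.
- If $t=H$, it contains $(c_0,0)$ when $c=c_{\rm acc}$, and is empty otherwise.

A set $X$ of nodes is *closed* if it is nonempty and meets both $E_1(v)$ and $E_2(v)$ for every $v\in X$.

If the machine accepts, the nodes $(c,t)$ for which $c$ accepts within $H-t$ steps form a closed set. Conversely, let $X$ be closed. Backward induction on $t$ shows that every configuration appearing in $X$ accepts. Following successors within $X$ reaches time $H$ and then $(c_0,0)$, so $c_0$ accepts. Hence a closed set exists exactly when the machine accepts.

A configuration's predecessor is determined by the previous state, the overwritten symbol, and the head movement. Each node therefore has at most $D$ predecessors under $E_1\cup E_2$, for a constant $D$. No node is its own successor.

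**Codes.** A *colored node* is a node together with one of $3D+3$ colors, written as a bit string $v$. Its code $\langle v\rangle$ has one coordinate for each tuple $(i,i',a,a')$, equal to $\mathbf 1\{v_i=a,\ v_{i'}=a'\}$. We allow $i=i'$.

We use a standard property of this encoding (cf. Padberg, 1989). A distribution over codes with mean $\frac12(\langle v\rangle+\langle v'\rangle)$, where $v\ne v'$, is uniform on those two codes. Indeed, any third string $z$ has some $z_i\ne v_i$ and some $z_{i'}\ne v'_{i'}$. The coordinate $(i,i',z_i,z_{i'})$ is $1$ in $\langle z\rangle$ and $0$ in the mean, so $z$ has probability zero.

The pair $\{v,v'\}$ can also be recovered from its midpoint in polynomial time. Coordinates with $i=i'$ give the bits on which the strings agree. The other coordinates give each remaining bit relative to the first disagreement.

**The system.** There is a mode $0$, and a mode $(j,\chi)$ for each $j\in\{1,2\}$ and color $\chi$. In mode $0$, the circuit accepts exactly the codes of colored nodes. In mode $(j,\chi)$, it accepts:

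- every code $\langle v\rangle$ for which $v$ does not have color $\chi$;
- every midpoint $\frac12(\langle v\rangle+\langle v'\rangle)$ for which $v$ has color $\chi$, $v'$ does not, and $v'\in E_j(v)$ when colors are ignored.

**A model gives a closed set.** By (M3), every $x$ in the support occurs with every mode. A calibrated integral forecast equals $x$, so mode $0$ shows that every such $x$ is a code.

Let $x=\langle z\rangle$, where $z$ has color $\chi$. Take a forecast that occurs with $x$ in mode $(j,\chi)$. It cannot be a single code, because that code would be $x$, whose color is excluded. It is therefore the midpoint of an accepted pair $v,v'$. By calibration and the property above, both codes lie in the support and $z\in\{v,v'\}$. The colors force $z=v$. Thus the nodes underlying the support form a closed set.

**A closed set gives a model.** For each $v\in X$, choose $\pi_j(v)\in X\cap E_j(v)$. Color $X$ so that $v$ and $\pi_j(v)$ always differ in color, as do distinct nodes with the same image under $\pi_j$. Each node must differ from at most $3D+2$ others, so greedy coloring succeeds. For every $(j,\chi)$, the pairs $\{v,\pi_j(v)\}$ with $v$ of color $\chi$ are now disjoint.

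Draw a uniform node of $X$, let $x$ be its colored code, and draw an independent uniform mode. If the node belongs to one of that mode's pairs, forecast the pair's midpoint. Otherwise, and always in mode $0$, forecast $x$. These forecasts are accepted and calibrated. ∎

### B.2 Interaction

**Proof of Theorem 1(b).** Every language in PSPACE has a public-coin interactive proof with perfect completeness and soundness error at most $\frac12$ (Shamir, 1992). After padding, the protocol has polynomially many rounds $\ell$. In round $j$, the verifier tosses one fair coin $r_j$ and the prover sends one bit. A polynomial-time predicate of the transcript decides acceptance.

Let $x$ consist of $\ell$ triples $(r_j,a_j,a'_j)$, where $a_j\oplus a'_j$ represents the prover's bit. The modes are $0,\dots,\ell$, so $n=3\ell$ and $K=\ell+1$. In mode $k$, the circuit requires $\beta$ to be integral on the first $k$ triples and $\frac12$ elsewhere. In mode $\ell$, it also requires $\beta$ to represent an accepting transcript.

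On a yes-instance, run the honest prover and split each of its bits into two random shares. Draw an independent uniform $k$ and reveal the first $k$ triples. Each remaining coordinate is conditionally a fair bit, so this is a model.

Now take any $\gamma$-model. Applying (M2) with $f=\mathbf 1\{\beta_i=0\}-\mathbf 1\{\beta_i=1\}$ gives
$$\Pr[\beta_i\in\{0,1\},\ x_i\ne\beta_i]\le\gamma .$$
Hence, outside an event $F$ of probability at most $(n+1)\gamma$, the circuit accepts and $x$ agrees with $\beta$ on the first $k$ triples.

Let $h_\kappa(x)$ be the largest acceptance probability that a prover can achieve after the first $\kappa$ rounds represented by $x$. For $\kappa<\ell$, let $g_\kappa(x)\in[-1,1]$ be that probability when the next coin is $1$, minus that probability when it is $0$. Both functions depend only on the first $\kappa$ triples, and
$$h_{\kappa+1}(x)-h_\kappa(x)\le f_\kappa(x):=(r_{\kappa+1}-\tfrac12)\,g_\kappa(x).$$

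Apply (M2) to the coordinate $r_{\kappa+1}$. Use the function that equals $g_\kappa(\beta)$ when $k=\kappa$ and the circuit accepts, and equals $0$ otherwise. The resulting integrand equals $f_\kappa(x)\mathbf 1\{k=\kappa\}$ outside $F$, and differs from it by at most $1$ on $F$. Therefore
$$\mathbb E[f_\kappa(x)\mathbf 1\{k=\kappa\}]\le(n+2)\gamma .$$
By (M3), $\mathbb E f_\kappa\le K(n+2)\gamma+\gamma\le K(n+3)\gamma$.

Likewise, $(1-h_\ell(x))\mathbf 1\{k=\ell\}$ vanishes outside $F$, so (M3) gives $\mathbb E[1-h_\ell]\le K(n+3)\gamma$. Adding these $K$ bounds yields
$$1-h_0\le K^2(n+3)\gamma=\tfrac13 .$$
On a no-instance $h_0\le\frac12$, so no $\gamma$-model exists. ∎

### B.3 Local Systems

**Proof of Lemma 2.** Build a circuit of fan-in two whose inputs are $K$ mode bits and the bits $\mathbf 1\{\beta_i=0\}$ and $\mathbf 1\{\beta_i=1\}$. It accepts when exactly one mode bit $\kappa$ is set and $\Psi(\beta,\kappa)=1$.

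Add a coordinate $g$ for every input and every gate. Read $\beta_g=\frac12$ as true and $\beta_g\in\{0,1\}$ as false. We require that each input derived from $\beta_i$ is correct, that each gate is correct, and that the output is true. Each requirement involves at most three coordinates, and we make it a test by listing its satisfying assignments. Finally, add the basic tests, and mark the cells $\beta_g=\frac12$ of the mode inputs.

An admissible forecast then describes an accepting computation. It agrees with exactly one marked cell, and its original coordinates satisfy $\Psi$ in that mode. Dropping the new coordinates from a $\gamma$-model therefore preserves (M1). It also preserves (M2) and (M3), since it only restricts the functions $f$.

Conversely, take a model $(x,\beta,k)$ of the original system. Draw the new bits $x_g$ uniformly and independently of everything else. Set $\beta_g=\frac12$ if wire $g$ is true on $(\beta,k)$, and $\beta_g=x_g$ otherwise. The extended forecast is admissible. It reveals exactly $(\beta,k)$ and the bits of the false wires, so it is calibrated. The mode remains uniform and independent of the extended string. ∎

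## C The Bayesian Game

**Proof of Theorem 2.** Suppose that $x_i$ has conditional mean $p$. The numerical reports $0,\frac12,1$ earn $-p$, $-\frac14$, and $-(1-p)$, respectively. The better of low and high earns $-\frac12\min(p,1-p)$. It therefore beats a numerical report $q$ by at least $|p-q|/2$, and ties with it when $p=q$.

At a pair $(i,T)$, a regular action gives welfare $-(x_i-q)(1-2q)\le0$, and an irregular action gives welfare at most $-1$. A pass gives welfare $0$, and a bet gives at most $-1$. Note also that Alice cannot affect her own payoff at pairs $(i,T)$, and Bob cannot affect his own at pairs with a mode.

**From a model to an equilibrium.** Recommend that Alice name the bits of $x$ and always pass. Recommend that Bob report the coordinates of $\beta$. His reports are optimal by calibration. Given $x$, each bet has expected payoff $0$, because the mode is uniform and independent of $x$. The welfare is $0$, since $x_i=\beta_i$ whenever $\beta_i$ is integral.

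**From an equilibrium to a model.** Take an $\varepsilon$-NFCE of welfare at least $-\varepsilon$. With probability at least $1-J\varepsilon$, the recommendations contain no bet and no irregular action.

Fix a pair $(i,T)$. In every memory state $y$ whose report $q(y)$ there is numerical, Bob can replace that report by the better of low and high. Summing over those states,
$$\sum_y\big|\mathbb E_y[x_i-q(y)]\big|\le2J\varepsilon. \tag{1}$$
Distinct numerical reports differ by at least $\frac12$. Applying (1) to $T$ and to the basic test of $i$ shows that they give different numerical reports on $i$ with probability at most $8J\varepsilon$.

Call $y$ *consistent* if all its reports are the coordinates of one admissible forecast. Let $\beta$ be that forecast and put $k=k(\beta)$. For other $y$, fix $\beta$ and $k$ arbitrarily. Let $x$ be Alice's recommended bits. Outside an event of probability at most $\Delta=9J^2\varepsilon$, Bob's strategy is consistent and Alice's contains no bet.

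Thus (M1) holds with error $\Delta$, and (1) gives (M2) with error $2J\varepsilon+\Delta$.

For (M3), put $A_{\xi,\kappa}=\mathbb E[\mathbf 1\{x=\xi\}(1/K-\mathbf 1\{k=\kappa\})]$. Alice can bet at type $\kappa$ whenever her bits $\xi$ have $A_{\xi,\kappa}>0$. This gains at least $(\sum_\xi A_{\xi,\kappa}^+-2\Delta)/J$, so
$$\sum_\xi A_{\xi,\kappa}^+\le J\varepsilon+2\Delta.$$
Since $\sum_\kappa A_{\xi,\kappa}=0$, we have $|A_{\xi,\kappa}|\le\sum_{\kappa'}A_{\xi,\kappa'}^+$. The error in (M3) is therefore at most
$$K\sum_\xi|A_{\xi,\kappa}|\le K^2(J\varepsilon+2\Delta)\le20K^2J^2\varepsilon .\qquad∎$$

## D The Game Without Chance

This appendix proves Theorem 3. A strategy of Alice consists of a first move and a string $x$. A strategy $y$ of Bob specifies an action and an answer $(d_p,r_p)$ for each stage $p$. Call $y$ *patient* if it never stops. Put $d_L=0$ and
$$V_p=\sum_{j=p}^{L}d_j,\qquad\text{so that}\qquad\sum_{p=1}^mV_p=\sum_{j=1}^mj\,d_j. \tag{2}$$

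### D.1 From a Model to an Equilibrium

Draw $(x,\beta)$ from the model. Independently, draw fair bits $r_1,\dots,r_m$ and a uniform position $e\in\{1,\dots,L\}$. For $p\le m$, set $V_p=0$ if $\beta$ agrees with $C_p$, and $V_p=1$ otherwise. Set $V_L=0$ and $d_p=V_p-V_{p+1}$.

Recommend to Bob the patient strategy with answers $(d_p,r_p)$. If $e=L$, recommend that Alice wait, with string $x$. Otherwise recommend audit$(e,d_e,r_e)$, with the all-zero string.

**Bob's incentives.** His recommendation reveals exactly $\beta$ and the bits $r_p$. Given it, $e$ is uniform, and $x$ has mean $\beta$ on the event $e=L$. We compare counterfactual values of the base payoff, conditional on the recommendation.

Each recommended answer earns $d_p\ge-1$, and any other answer earns $-1$. Continuing at stage $p$ is worth $V_p/L\ge0$. Quitting and guessing are worth $0$. A challenge is worth $\sigma(\beta_i-q)/L$, which is $0$ when $V_p=0$ and at most $1/L$ otherwise. All his immediate regrets are nonpositive, so Lemma 1 gives $R_2=0$.

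**Alice's incentives.** A recommended audit earns $1$, which is her largest payoff. When told to wait, she earns $0$ whatever string she uses.

If she audits instead, she matches $r_p$ with probability $\frac12$, so she earns at most $(1-M)/2<0$. If she bets on a marked cell $C_p$, then $V_{p+1}=0$, so $d_p=0$ exactly when $\beta$ agrees with $C_p$. Given $x$, this has probability $1/K$, and the bet earns $0$.

**Welfare.** Every leaf reached is regular and has welfare $-Le\,d_e-BL\,d_e$. By (2), its expectation is $-\sum_pV_p-BV_1=-m_0$.

### D.2 From an Equilibrium to a Model

Let $\mu$ be any $\varepsilon$-NFCE. For each memory state $y$ of Bob that has positive probability, define
$$w=\mathbb E_y[1],\qquad w_j=\mathbb E_y[\mathbf 1\{e=j\}],\qquad\theta=\mathbb E_y[\mathbf 1\{\text{irregular leaf}\}],$$
$$\eta=\mathbb E_y[b]+R_2(y),\qquad\zeta=L\eta+2\theta+R_2(y).$$
We suppress the dependence on $y$. By Lemma 1, the total $Z=\sum_y\zeta$ satisfies
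$$Z\le L\,\mathbb E[b]+2\Pr[\text{irregular leaf}]+(L+1)\varepsilon. \tag{3}$$

**Positions are nearly uniform.** Deviating to guess$(j,\pm1)$ shows that
$$|w_j-w/L|\le\eta\quad\text{for every }j. \tag{4}$$
In particular, $\eta$ and $\zeta$ are nonnegative.

Call $y$ *good* if $\zeta<w/(8L)$, and *bad* otherwise. Then
$$\Pr[\text{bad}]\le8LZ. \tag{5}$$
Every good strategy is patient. Indeed, if $y$ ever stops, then every outcome with $e=L$ is irregular. This gives $\theta\ge w_L\ge w/L-\eta$, and hence $\zeta\ge w/L$.

**Continuation values certify cells.** Let $y$ be good. At regular leaves $b=d_e$, and at other leaves $|b-d_e|\le2$. By (4), the memory-weighted value of continuing at stage $p$ satisfies
$$\mathbb E_y[b\,\mathbf 1\{e\ge p\}]\le\sum_{j\ge p}w_jd_j+2\theta\le\frac wLV_p+L\eta+2\theta .$$
Since $y$ allows every stage, Lemma 1 bounds the value of each way of stopping at stage $p$ by $wV_p/L+\zeta$.

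Quitting gives $V_p>-\frac18$. Since $V_p$ is an integer, $V_p\ge0$. If $V_p=0$ and $C_p$ assigns $q$ to coordinate $i$, the two challenges give
$$\big|\mathbb E_y[(x_i-q)\mathbf 1\{e=L\}]\big|\le\zeta. \tag{6}$$

Two cells with value $V_p=0$ cannot conflict. Otherwise (6) would give $w_L/2\le2\zeta$, so $w_L<w/(2L)$, whereas (4) gives $w_L>7w/(8L)$.

Each test therefore has at most one cell of value $0$, and $\sum_pV_p\ge m_0$. Call $y$ *perfect* if it is good and equality holds. A perfect strategy has exactly one cell of value $0$ in every test, and all its other cells have value $1$.

**Welfare forces perfection.** For every $y$,
$$\sum_pV_p-m_0\ge\mathbf 1\{y\text{ imperfect}\}-L^2\,\mathbf 1\{y\text{ bad}\}. \tag{7}$$
For good $y$, this follows from integrality. For bad $y$, (2) shows that the left side is at least $-m(m+1)/2-m\ge1-L^2$.

Next, every pure profile satisfies
$$u_1+u_2\le-Le\,d_e-BL\,b-2B\,\mathbf 1\{\text{irregular leaf}\}. \tag{8}$$
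At regular leaves this is an equality. At irregular leaves, the left side is at most $-M+3+L^2+BL$, and the right side is at least $-L^2-BL-2B$. The choice $M=4BL$ suffices because $2B\le BL$ and $3+2L^2\le BL$.

By (2) and (4),
$$\mathbb E[Le\,d_e]\ge\mathbb E\Big[\sum_pV_p\Big]-L^2Z .$$
Let $W$ be the welfare of $\mu$. Take expectations in (8), and apply the last inequality together with (3), (5), and (7):
$$-W-m_0\ge\Pr[\text{imperfect}]-8L^3Z-L^2Z+B\big(Z-(L+1)\varepsilon\big).$$
Since $B=10L^3$, it follows that
$$\Pr[\text{imperfect}]+Z\le-W-m_0+B(L+1)\varepsilon. \tag{9}$$
Taking $\varepsilon=0$ proves that no NFCE has welfare above $-m_0$.

From now on, assume $W\ge-m_0-\varepsilon$ and $100L^7\varepsilon\le1$. Then (9) gives
$$\Pr[\text{imperfect}]+Z\le\Delta:=20L^4\varepsilon\le\tfrac12 .$$
Summing (4) over $y$ also gives $\Pr[e=L]\ge(1-Z)/L\ge1/(2L)$.

**The model.** For perfect $y$, read $\beta$ from the cells of value $0$ in the basic tests. No other cell of value $0$ conflicts with these. Hence $\beta$ is admissible, and it agrees with $C_p$ exactly when $V_p=0$. Put $k=k(\beta)$. For imperfect $y$, fix $\beta$ and $k$ arbitrarily.

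Our model is the law of $(x,\beta,k)$ conditional on $e=L$. The conditioning multiplies each error by at most $2L$. In particular, (M1) holds with error $2L\Delta$.

For (M2), apply (6) to the basic tests:
$$\sum_y\big|\mathbb E_y[(x_i-\beta_i)\mathbf 1\{e=L\}]\big|\le Z+\Pr[\text{imperfect}]\le\Delta .$$
Since $(\beta,k)$ is a function of $y$, the error in (M2) is at most $2L\Delta$.

For (M3), let $C_p$ be marked cell $\kappa$. If $y$ is perfect, the empty cell $C_{p+1}$ has value $0$, so $d_p=0$ exactly when $k=\kappa$. Against such a $y$, switching from wait to bet$(p)$ gains Alice exactly $1/K-\mathbf 1\{k=\kappa\}$. Against any $y$, it gains at least $1/K-1$. Put
$$A_{\xi,\kappa}=\mathbb E\big[\mathbf 1\{e=L,\ x=\xi\}\,(1/K-\mathbf 1\{k=\kappa\})\big].$$
Alice can make the switch in precisely those memory states $(\text{wait},\xi)$ that have $A_{\xi,\kappa}>0$. Therefore
$$\sum_\xi A_{\xi,\kappa}^+\le\varepsilon+\Pr[\text{imperfect}]\le2\Delta .$$
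Since $\sum_\kappa A_{\xi,\kappa}=0$, we get $\sum_\xi|A_{\xi,\kappa}|\le2K\Delta$. Using $K\le L$, the error in (M3) is at most
$$2L\cdot K\cdot2K\Delta\le80L^7\varepsilon .$$
All three errors are at most $100L^7\varepsilon$, which proves Theorem 3. ∎

## E Completeness

**Proof of Theorem 4.** An input of length $N$ has at most $2^N$ pure profiles. The NFCEs are the distributions satisfying one linear inequality for each triple $(i,y,y')$. Linear programming therefore solves the exact problem in exponential time.

For hardness, compose Theorem 1(a) and Lemma 2 with Theorem 2 or Theorem 3, taking $\varepsilon=0$. The threshold is $0$ or $-m_0$, respectively. Multiplying the payoffs and threshold by $4K$ or $2KL$, respectively, makes them integers of polynomial magnitude. In the Bayesian game, each type has at most $125$ actions. ∎

**Proof of Theorem 5.** For hardness, use Theorem 1(b) in the same compositions. Choose an inverse-polynomial $\varepsilon$ for which $20K^2J^2\varepsilon$, or $100L^7\varepsilon$, is at most the $\gamma$ of that theorem. Then divide the payoffs, threshold, and slack by a polynomial bound on the payoffs.

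For membership, we run multiplicative weights (Arora et al., 2012) over pure profiles without storing the weights. Ito (2010) similarly places an exponentially large approximate linear program in PSPACE.

Let $P$ be the number of players. We may assume $|\tau|\le P$, since other thresholds are trivial. Call the following functions of a profile $s$ *constraints*:
$$\tau-\sum_iu_i(s),\qquad u_i(\phi(s_i),s_{-i})-u_i(s)\quad\text{for each }i\text{ and }\phi .$$
They are bounded in absolute value by $G=2P$. Put $\alpha=\varepsilon/(2G^2)$ and $Q=\lceil4G^2N/\varepsilon^2\rceil$.

In round $t=1,\dots,Q$, let $\mu_t$ be proportional to
$$\omega_t(s)=\prod_{t'<t}\big(1-\alpha g_{t'}(s)\big).$$
Examine the welfare constraint and each player's best swap deviation under $\mu_t$, breaking ties lexicographically. If none has expectation above $\varepsilon$, accept. Otherwise let $g_t$ be the first that does. Reject if all $Q$ rounds pass without acceptance.

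Acceptance exhibits an $\varepsilon$-NFCE of welfare at least $\tau-\varepsilon$, so every no-instance is rejected.

Suppose the algorithm rejects although an NFCE $\mu^*$ has welfare at least $\tau$. Each round multiplies the total weight by at most $1-\alpha\varepsilon$. Every constraint has nonpositive expectation under $\mu^*$, and $\ln(1-z)\ge-z-z^2$ for $|z|\le\frac12$. Hence
$$-Q\alpha^2G^2\le\mathbb E_{\mu^*}\ln\omega_{Q+1}(s)\le\ln\sum_s\omega_{Q+1}(s)\le N\ln2-Q\alpha\varepsilon .$$
This gives $Q\varepsilon^2/(4G^2)\le N\ln2$, contradicting the choice of $Q$.

It remains to bound the space. To evaluate $g_t(s)$, enumerate profiles and replacement strategies, keeping only running sums and maxima. This computes the welfare, each total $\sum_yR_i(y)$, and the best replacement for $s_i$. Whenever a weight is needed, recompute it from $g_1,\dots,g_{t-1}$. The recursion has depth $O(Q)$. The terms of each sum share a denominator of polynomial bit length, so every level of the recursion uses polynomial space. ∎

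**Proof of Corollary 1.** Take the game $\Gamma$ obtained from Theorem 1(a), and put $\lambda=1/(8M)$. Add a third player who moves first, choosing *in* or *out*. After out, all payoffs are $0$. After in, $\Gamma$ is played with payoffs
$$\tfrac12+\lambda(u_1+m_0),\qquad\lambda u_2,\qquad\lambda(u_1+u_2+m_0),$$
all of which lie in $[-1,1]$.

Suppose that an NFCE recommends in with positive probability. Conditional on that recommendation, the strategies of Alice and Bob form an NFCE of $\Gamma$. The third player's incentive constraint says that its welfare in $\Gamma$ is at least $-m_0$. By Theorem 3, that welfare is exactly $-m_0$ and the system has a model.

Every NFCE of the new game thus has welfare $\frac12\Pr[\text{in}]$, and this is $0$ if the system has no model. If the system has a model, always recommending in, together with the equilibrium of Appendix D.1, gives an NFCE of welfare $\frac12$. ∎
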